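\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}\newcommand{\h}{\mathbf h}
\newcommand{\uu}{\mathbf u}\newcommand{\vv}{\mathbf v}\newcommand{\bb}{\mathbf b}\newcommand{\cc}{\mathbf c}
\newcommand{\maj}{\mathfrak M}\newcommand{\mi}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\rad}{rad}

\title{\large\bf ON THE PRIME VALUES OF CUBIC FORMS\\ IN FIVE OR MORE VARIABLES}
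\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $C\in\Z[x_1,\dots,x_n]$ be an irreducible cubic form which cannot be expressed in fewer than five linear forms. We prove the Bateman--Horn conjecture for $C$, that is, an asymptotic formula for the number of integer points $\x$ in an expanding box at which $|C(\x)|$ is prime. Nothing is assumed about the singularities of $C$. Outside two explicit families of forms, arbitrary terms of lower degree may be added. We also treat the M\"obius and divisor functions, and show that almost every locally represented integer is represented.
\end{abstract}

\tableofcontents

\section{Introduction}
An irreducible polynomial $F\in\Z[x_1,\dots,x_n]$ is expected to take prime values with a frequency governed by its local densities. Put $\vartheta(m)=\log|m|$ if $|m|$ is prime and $\vartheta(m)=0$ otherwise, and let $\nu_F(p)$ be the number of zeros of $F$ modulo $p$. For a fixed closed box $\mathcal B\subset\R^n$ and an arithmetic function $f$, write
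\[
\Sigma_F(f;X)=\sum_{\x\in X\mathcal B\cap\Z^n}f(F(\x)),\qquad
\mathfrak S(F)=\prod_p\frac{1-p^{-n}\nu_F(p)}{1-p^{-1}}.
\]
The conjecture of Bateman and Horn \cite{BH}, in its multivariable form \cite[Appendix A]{DS}, predicts that $\Sigma_F(\vartheta;X)\sim\mathfrak S(F)\vol(\mathcal B)X^n$.

Beyond degree two, the main results in few variables concern polynomials related to norm forms. Friedlander and Iwaniec \cite{FI} treated $x_1^2+x_2^4$, Heath-Brown \cite{HB01} treated $x_1^3+2x_2^3$, Heath-Brown and Moroz \cite{HBM} general binary cubic forms, and Maynard \cite{May} incomplete norm forms.

For cubic polynomials of no special shape, Pleasants \cite{Pl} obtained infinitely many prime values in the nondegenerate case with $n\ge10$, under the necessary conditions. Destagnol and Sofos \cite{DS} proved the conjecture when the singular locus of the cubic part has codimension at least $9$ in $\CC^n$. The problem is closely tied to the equation $F(\x)=F(\y)$. When the codimension is at least $5$, this equation lies in the range of the Kloosterman method of Heath-Brown \cite{HB83} and Browning and Heath-Brown \cite{BHB}. Indeed, Hooley \cite{Ho} showed that a nonsingular quinary cubic form represents almost all locally represented integers. Recently Bonolis, Browning, Glas and Wang \cite{BBGW} proved that every cubic form in ten variables has a nontrivial rational zero. They run the circle method under the assumption that there is no such zero, and this assumption fails for $F(\x)-F(\y)$.

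Here we treat cubic forms in five or more variables with arbitrary singularities. The number of \emph{essential variables} of a form is the least number of linear forms in which it can be written. We call a cubic form $C$ \emph{exceptional} if
\begin{equation}\label{exc}
\text{(I)}\quad C=\ell_1Q+a\ell_2^3\qquad\text{or}\qquad
\text{(II)}\quad C=\ell_1^2\ell_3+\ell_1\ell_2\ell_4+\ell_2^2\ell_5,
\end{equation}
with rational linear forms $\ell_i$, a rational quadratic form $Q$ and $a\in\Q$. The singular locus of such a form has codimension at most $3$.

\begin{theorem}\label{main}
Let $F\in\Z[x_1,\dots,x_n]$ be a cubic polynomial whose cubic part $C$ is irreducible over $\Q$ and has at least five essential variables. Suppose that $F=C$, or that $C$ is not exceptional. Then for every $A>0$,
\[
\Sigma_F(\vartheta;X)=\mathfrak S(F)\vol(\mathcal B)X^n+O\bigl(X^n(\log X)^{-A}\bigr).
\]
The product $\mathfrak S(F)$ converges absolutely, and is positive unless $F$ has a fixed prime divisor.
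\end{theorem}

\begin{theorem}\label{second}
Let $F$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] For every $A>0$ the M\"obius function satisfies $\Sigma_F(\mu;X)\ll X^n(\log X)^{-A}$.
\item[(ii)] If $C>0$ on $\mathcal B$ and $k\ge2$, there are constants $c_{k,r}(F)$ and $\delta>0$ such that the $k$-th divisor function satisfies
\[
\Sigma_F(\tau_k;X)=\sum_{r=0}^{k-1}c_{k,r}(F)\int_{X\mathcal B}(\log C(\x))^r\,d\x+O(X^{n-\delta}).
\]
\item[(iii)] The integers represented by $F$ over every $\Z_p$, but not over $\Z$, have density zero.
\end{enumerate}
\end{theorem}

Since $|F(\x)|\le X^3(\log X)^{-6}$ at only $O(X^n(\log X)^{-2})$ points, the number of $\x\in X\mathcal B\cap\Z^n$ with $|F(\x)|$ prime is $(\mathfrak S(F)\vol(\mathcal B)+o(1))X^n/(3\log X)$. Thus the conjecture holds for every cubic form with at least five essential variables. For singular loci of codimension at least $5$ this should also be accessible by the methods of \cite{BHB,HB83,Ho}. The main point is that no such condition is needed. For instance, every singular irreducible cubic threefold other than a cone is covered.

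As in \cite{DS}, Cauchy's inequality and Parseval's identity reduce the problem to a mean square over the minor arcs. We bound it by comparing $F(\x)$ only with those $F(\y)$ for which $\x\equiv\y\pmod p$, and averaging over primes $p$ slightly smaller than $X^{1/2}$. Related devices are Vaughan's efficient differencing \cite{Va} and Heath-Brown's averaged van der Corput method \cite{HB07}. This step loses nothing in the main term, and it leaves quadratic equations with large coefficients. We control these by an elementary mean value estimate, which plays the role of the bounds for Petersson norms of theta series in \cite{Wa}.

\paragraph{Notations.}
We write $e(z)=e^{2\pi iz}$, and $p$ is always a prime. The functions $\mu$ and $\tau_k$ are taken to be even and to vanish at $0$. A star restricts a sum to reduced residues. We use $|\x|$ for the Euclidean norm, $\|M\|$ for the operator norm, and $\|\alpha\|$ for the distance to the nearest integer. A \emph{weight} is a real smooth function $w$ supported in a fixed ball, and $\|w\|_N$ is its $C^N$ norm, where $N$ is large in terms of $n$. The number $\eps>0$ is arbitrarily small, and $\delta>0$ is a constant which may change from line to line. Implied constants may depend on $F,\mathcal B,A,k,\eps$ and the ball. The Hessian matrix of $C$ at $\h$ is $M(\h)$, and
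\[Z_r=\{\h\in\CC^n:\rank M(\h)\le r\}.\]
Rational subspaces are identified with their complexifications.

\section{The proofs of Theorems \ref{main} and \ref{second}}
\subsection{Setting up the circle method}
The form $C$ is absolutely irreducible, since otherwise it would be a product of three conjugate linear forms.

For $Y>1$ let $R_Y(\alpha)$ be the first minimum, in the maximum norm, of the lattice $\{(q,Y(q\alpha-a)):q,a\in\Z\}$. Then $1\le R_Y(\alpha)\le Y^{1/2}$, and the second minimum is $\asymp Y/R_Y(\alpha)$. Counting lattice points in squares of side $B\ge1$ gives
\begin{equation}\label{lin}
\sum_{|v|\le B}\bigl(1+YB^{-1}\|\alpha v\|\bigr)^{-2}\ll1+\frac B{R_Y(\alpha)}+\frac{B^2}Y.
\end{equation}
Let $\maj_Y(L)=\{\alpha\in\R/\Z:R_Y(\alpha)\le L\}$, with complement $\mi_Y(L)$. The set $\maj_Y(L)$ has measure $O(L^2/Y)$. If $2L^2<Y$, it is the disjoint union of the arcs $|\alpha-a/q|\le L/(qY)$ with $q\le L$ and $(a,q)=1$. We omit the subscript when $Y=X^3$.

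Let $\mathcal E$ be the hyperplane $\ell_1=0$ if $C$ is of type (I), and let $\mathcal E$ be empty otherwise. For a weight $w$ put
\[S(\alpha)=\sum_{\x\in\Z^n\setminus\mathcal E}w(\x/X)e(\alpha F(\x)).\]
The central estimate of the paper is
\begin{equation}\label{ms}
\int_{\mi(L)}|S(\alpha)|^2\,d\alpha\ll\|w\|_N^2X^{2n-3}L^{-\delta}\qquad(1\le L\le X^{1/4}).
\end{equation}

To apply it, let $\Delta\ge X^{-1}$ be small. Choose $0\le w\le1$ equal to $1$ on $\mathcal B$, vanishing outside the $\Delta$-neighbourhood of $\mathcal B$, and with $\|w\|_N\ll\Delta^{-N}$. Fix $\psi\in C_c^\infty(\R)$ equal to $1$ near $C(\mathcal B)$, and put $T(\alpha)=\sum_mf(m)\psi(m/X^3)e(\alpha m)$. With $f^*=\max_{m\ll X^3}|f(m)|$ we have
\begin{equation}\label{split}
\Sigma_F(f;X)=I_{\maj}+I_{\mi}+O(\Delta X^nf^*),
\end{equation}
where $I_\maj$ and $I_\mi$ are the integrals of $S(\alpha)T(-\alpha)$ over $\maj(L)$ and $\mi(L)$.

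\subsection{Contribution from the minor arcs}
Cauchy's inequality, Parseval's identity and \eqref{ms} give
\begin{equation}\label{Im}
I_\mi\ll\Delta^{-N}L^{-\delta}X^nf^*.
\end{equation}
We deduce \eqref{ms} from three statements, which are proved in Sections \ref{srank}, \ref{sfive} and \ref{sexc} respectively. Condition \eqref{good} is a geometric version of Davenport's condition in \cite{Da}.

\begin{lemma}\label{geom}
If $C$ is not exceptional, there is a rational subspace of dimension five on which its restriction is absolutely irreducible and satisfies
\begin{equation}\label{good}
\dim Z_r\le r\qquad(0\le r\le4).
\end{equation}
\end{lemma}

\begin{proposition}\label{five}
Let $n=5$, and let $C$ be absolutely irreducible and satisfy \eqref{good}. Let $F$ be an integer polynomial with cubic part $C$ whose terms of degree $j$ have coefficients $O(X^{3-j})$. If $\mathcal E=\emptyset$ and $\|w\|_N\le1$, then uniformly in $F$ and $w$,
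\[\int_{\mi(X^{1/4})}|S(\alpha)|^2\,d\alpha\ll X^{7-\delta}.\]
\end{proposition}

\begin{proposition}\label{special}
If $F=C$ is exceptional, then \eqref{ms} holds for $L=X^{1/4}$.
\end{proposition}

We may assume that $\|w\|_N\le1$. If $C$ is not exceptional, choose a basis of $\Z^n$ whose first five vectors span the subspace in Lemma \ref{geom}. Fix the other $n-5$ coordinates, and apply Proposition \ref{five} and Minkowski's inequality. Thus \eqref{ms} holds for $L=X^{1/4}$ in all cases.

To reach smaller $L$, put
\[s(q,a)=q^{-n}\sum_{\x\bmod q}e(aF(\x)/q),\qquad J(\beta)=\int w(\x)e(\beta C(\x))\,d\x.\]
Splitting into residue classes modulo $q$, we find for $\max(q,q|\beta|)\ll L$ that
\begin{equation}\label{approx}
S(a/q+\beta X^{-3})=X^ns(q,a)J(\beta)+O(\|w\|_NLX^{n-1}).
\end{equation}
Hence, for $L\le X^{1/4}$,
\[X^{3-2n}\int_{\maj(2L)\setminus\maj(L)}|S(\alpha)|^2\,d\alpha=\Phi(L)+O(L^3/X),\]
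where
\[\Phi(L)=\sum_q\sideset{}{^*}\sum_{a\bmod q}|s(q,a)|^2\int_{L<\max(q,q|\beta|)\le2L}|J(\beta)|^2\,d\beta\]
does not depend on $X$. The choice $X=L^4$ shows that $\Phi(L)\ll L^{-\delta}$. Returning to general $X$ and summing dyadically, we obtain \eqref{ms}. Taking a fixed $w$ with $J(0)\ne0$, we also get
\begin{equation}\label{tail}
\sum_{L<q\le2L}\ \sideset{}{^*}\sum_{a\bmod q}|s(q,a)|^2\ll L^{-\delta}.
\end{equation}

\subsection{Contribution from the major arcs}
The function $S_F(q)=\sum^*_{a\bmod q}s(q,a)$ is multiplicative. By the Lang--Weil estimate, $S_F(p)=p^{1-n}\nu_F(p)-1\ll p^{-1/2}$.

Let $f=\vartheta$ and $L=(\log X)^B$. The Siegel--Walfisz theorem gives
\[T(-a/q-\beta X^{-3})=X^3\frac{\mu(q)}{\varphi(q)}\widehat\psi(\beta)+O(X^3L^{-3})\]
on $\maj(L)$. By Fourier inversion $\int J\widehat\psi=\int w$, and the range $|\beta|>L/q$ contributes $O(q/L)$ to this integral. Take $\Delta=(\log X)^{-A-1}$. Then \eqref{approx} yields
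\[I_\maj=X^n\int w\cdot\sum_{q=1}^\infty\frac{\mu(q)S_F(q)}{\varphi(q)}+O(X^nL^{-1/4}).\]
The series converges absolutely, and its Euler product is $\mathfrak S(F)$. Theorem \ref{main} follows from \eqref{split} and \eqref{Im} on taking $B$ large. For $f=\mu$ the same argument has no main term, and gives Theorem \ref{second}(i).

For (ii) we take $\psi$ supported in $(0,\infty)$. Lapkova and Zhou \cite[Lemma 2.5 and (3.3)]{LZ} show that for $(a,q)=1$ and $q\le U^{1/(k+1)}$,
\[\sum_{1\le m\le U}\tau_k(m)e(am/q)=\sum_{r=0}^{k-1}\beta_{k,r}(q)\int_0^U(\log u)^r\,du+O\bigl(qU^{1-2/(k+1)+\eps}\bigr),\]
where $\beta_{k,r}(q)\ll q^{-1+\eps}$ is independent of $a$. By \eqref{tail} and Cauchy's inequality, the series $c_{k,r}(F)=\sum_q\beta_{k,r}(q)S_F(q)$ converges absolutely, and the terms $q>L$ contribute $O(L^{-\delta})$. Let $L$ be a small power of $X$. Partial summation and the preceding computation, with $\psi(u)\log^r(X^3u)$ in place of $\psi$, give
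\[I_\maj=X^n\sum_rc_{k,r}(F)\int w(\x)\log^r\bigl(X^3C(\x)\bigr)\,d\x+O(\Delta^{-N}X^{n-\delta}).\]
Taking $\Delta^{-1}$ to be a much smaller power of $X$ proves (ii).

For (iii), fix $w\ge0$ positive on a ball whose image under $C$ contains $[-1,1]$. Now $s(q,a)$ is the Fourier transform of the image of Haar measure under $F:\widehat\Z^n\to\widehat\Z$, and $J$ is that of the image of $w(\x)\,d\x$ under $C$. Since $\Phi(L)\ll L^{-\delta}$, these measures have densities $\mathfrak s$ and $\mathfrak j$ in $L^2$. We have $\mathfrak j>0$ almost everywhere on $[-1,1]$. Also $\mathfrak s=\prod_p\mathfrak s_p$ almost everywhere, with $\mathfrak s_p>0$ at all noncritical values in $F(\Z_p^n)$. As $\int\mathfrak s=1$, the zero-one law shows that $\mathfrak s>0$ almost everywhere on the closed set $\Omega=\prod_pF(\Z_p^n)$.

Let $g_L$ be the continuous function obtained from $\mathfrak s\otimes\mathfrak j$ by keeping the frequencies with $\max(q,q|\beta|)\le L$. Write $S(\alpha)=\sum_mr(m)e(\alpha m)$. By \eqref{ms} and \eqref{approx}, the difference $X^{3-n}r(m)-g_L(m,m/X^3)$ has mean square $O(L^{-\delta})$ over $|m|\le X^3$. The points $(m,m/X^3)$ equidistribute in $\widehat\Z\times[-1,1]$. So, for any $\lambda>0$, the unrepresented integers in $\Omega$ have upper density
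\[\ll\operatorname{meas}\{(m,t)\in\Omega\times[-1,1]:|g_L(m,t)|\le\lambda\}+\lambda^{-2}L^{-\delta}.\]
Letting $L\to\infty$ and then $\lambda\to0$ proves (iii).

\section{The mean square in five variables}\label{sfive}
\subsection{Two auxiliary estimates}
Let $M$ be a nonsingular symmetric integer $n\times n$ matrix with $\|M\|\le H$. Let $d_1\mid\dots\mid d_n$ be its elementary divisors and $\sigma_1\ge\dots\ge\sigma_n$ its singular values. We measure its degeneracy at all places at once by the numbers $\eta_i=Hd_i/\sigma_i$, which satisfy
\[1\le\eta_1\le\dots\le\eta_n,\qquad\eta_1\cdots\eta_n=H^n.\]
Put $E=\eta_1\cdots\eta_{n-2}$. The next two lemmas are proved in Sections \ref{squad} and \ref{sdiv}.

\begin{lemma}\label{quad}
Let $n\in\{4,5\}$, $2\le H\le X$, $Y=HX^2$ and $L\ge1/2$. Let $G\in\Z[z_1,\dots,z_n]$ be quadratic, with Hessian matrix $M$ as above. For distinct integers $m_1,\dots,m_K$ and weights with $\|\omega_j\|_N\ll1$, put $\theta_j(\gamma)=\sum_\z\omega_j(\z/X)e(\gamma(G(\z)+m_j))$. Then, uniformly in $G$,
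\[
\frac1K\sum_{j\le K}\Bigl|\int_{\mi_Y(L)}\theta_j\Bigr|\ll\frac{X^{n-2+\eps}E^{1/2}}{HL^{n/2-2}}
+\frac{X^{n/2+\eps}}{K^{1/2}}\Bigl(E\eta_{n-1}^{1/2}+\frac{E\eta_{n-1}}H+\frac{H^{n-1}}{X^2}\Bigr)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{hess}
Let $C$ be as in Proposition \ref{five}, and let $\h$ run over the integer vectors with $|\h|\le c_1H$, where $c_1>0$ is small in terms of $C$.
\begin{enumerate}
\item[(i)] For nonsingular $M(\h)$ put $D(\h)=\eta_1\eta_2\eta_3\eta_4^2$. Then $\sum_\h D(\h)^{1/5}\ll H^{5+\eps}$.
\item[(ii)] There are $O(H^{19/5+\eps})$ vectors $\h$ with $M(\h)$ nonsingular and $\eta_2>H^{2/5}$.
\item[(iii)] For each rational hyperplane $\Pi\subset Z_4$ there is a rational hyperplane $V$ with the following property. Let $M'(\h)$ be the restriction of the bilinear form $M(\h)$ to $V$, written in a basis of $V\cap\Z^5$. For all but $O(H^{23/6+\eps})$ vectors $\h\in\Pi$, the matrix $M'(\h)$ is nonsingular and has $\eta_1\eta_2\eta_3\le H^{1/2}$.
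\end{enumerate}
\end{lemma}

\subsection{Differencing}
We now prove Proposition \ref{five}. With a large constant $c_0$, put
\[P=X^{49/100},\qquad H=c_0X/P,\qquad Y=HX^2,\qquad L_0=H^{9/20}.\]
Let $\mathbb E_p$ denote the average over primes $P<p\le2P$, and set
\[\cV_p=\sum_{\substack{F(\x)=F(\y)\\ \x\equiv\y\ (\mathrm{mod}\ p)}}w(\x/X)w(\y/X).\]
For large $p$ the form $C$ is absolutely irreducible modulo $p$, and hence so is $F-m$ for every $m$. By Lang--Weil, the solutions of $F(\x)=m$ lie in at most $p^4(1+O(p^{-1/2}))$ residue classes modulo $p$. Cauchy's inequality over these classes gives
\begin{equation}\label{cs}
\int_0^1|S|^2=\sum_m\Bigl(\sum_{F(\x)=m}w(\x/X)\Bigr)^2\le\bigl(1+O(P^{-1/2})\bigr)\mathbb E_p\,p^4\cV_p.
\end{equation}
Write $\x=\z+\frac{p+1}2\h$ and $\y=\z-\frac{p-1}2\h$ with $\z,\h\in\Z^5$. Then $|\z|\ll X$ and $|\h|\le c_1H$. Taylor expansion about $\z+\h/2$ shows that
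\begin{equation}\label{diff}
\frac{F(\x)-F(\y)}p=G_\h(\z)+\frac{p^2-1}4C(\h),\qquad G_\h(\z)=F(\z+\h)-F(\z).
\end{equation}
The polynomial $G_\h$ has Hessian matrix $M(\h)$ and does not depend on $p$. Put
\[\theta_{\h,p}(\gamma)=\sum_\z w(\x/X)w(\y/X)\,e\Bigl(\gamma\,\frac{F(\x)-F(\y)}p\Bigr),\qquad \cV_p(\h)=\int_0^1\theta_{\h,p},\]
so that $\cV_p=\sum_\h\cV_p(\h)$.

We first compare the major arcs of the two problems. Let $I(\beta)=\int w(\x/X)e(\beta F(\x))\,d\x$. Divided by $Y$, the polynomial \eqref{diff} has bounded coefficients in the variables $\z/X$ and $\h/H$. For $a/q+\beta\in\maj_Y(L_0)$ we have $q(1+Y|\beta|)\le2H^{9/20}$. Therefore, in Poisson summation over $(\z,\h)$ modulo $q$, the nonzero frequencies are negligible. The map $(\z,\h)\mapsto(\x,\y)$ has determinant $\pm p^5$, and $q<p$. With $p\overline p\equiv1\pmod q$ we obtain
\[\sum_\h\theta_{\h,p}(a/q+\beta)=p^{-5}|s(q,a\overline p)|^2|I(\beta/p)|^2+O(X^{-5}).\]
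Similarly $S(a/q+\beta)=s(q,a)I(\beta)+O(X^{-5})$ on $\maj(L_0)$. Since $pY\ge X^3$, it follows that
\begin{equation}\label{cmp}
p^4\sum_\h\int_{\maj_Y(L_0)}\theta_{\h,p}\le\int_{\maj(L_0)}|S|^2+O(1).
\end{equation}

We shall show that for $1/2\le L\le L_0$,
\begin{equation}\label{goal}
\sum_\h\mathbb E_p\Bigl|\int_{\mi_Y(L)}\theta_{\h,p}\Bigr|\ll X^3H^4\bigl(X^\eps H^{1/5}L^{-1/2}+X^{-\delta}\bigr).
\end{equation}
Note that $P^4X^3H^4\asymp X^7$ and that $\mi_Y(1/2)$ is the whole circle. The case $L=1/2$ gives $\mathbb E_p\,p^4\cV_p\ll X^{7+\eps}H^{1/5}$, so the term $O(P^{-1/2})$ in \eqref{cs} contributes $O(X^{7-\delta})$. The case $L=L_0$, together with \eqref{cs} and \eqref{cmp}, then gives
\[\int_0^1|S|^2\le\int_{\maj(L_0)}|S|^2+O(X^{7-\delta}).\]
As $L_0\le X^{1/4}$ for large $X$, this is Proposition \ref{five}.

\subsection{The generic differences}
Call $\h$ \emph{generic} if $C(\h)\det M(\h)\ne0$ and $\eta_2\le H^{2/5}$. For such $\h$ the integers $(p^2-1)C(\h)/4$ are distinct, so Lemma \ref{quad} applies with $n=5$ and $K\asymp P/\log P$. The $\eta_i$ increase and $D=D(\h)\le H^5$, whence
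\begin{align*}
E&\le\eta_2D^{2/5}\le H^{2/5}D^{2/5},\\
E\eta_4^{1/2}&\le(\eta_1\eta_2)^{1/2}D^{1/2}\le H^{9/10}D^{2/5},\\
E\eta_4&\le(\eta_1\eta_2)^{1/3}D^{2/3}\le H^{8/5}D^{2/5}.
\end{align*}
Also $H^4/X^2\ll H^{9/10}$. By Lemma \ref{hess}(i), the generic $\h$ contribute to \eqref{goal} at most
\[\ll X^{3+\eps}H^4\bigl(H^{1/5}L^{-1/2}+(XP)^{-1/2}H^{29/20}\bigr).\]
This is acceptable, because $(XP)^{-1/2}H^{29/20}\asymp X^{-11/2000}$.

\subsection{The remaining differences}
By Lemma \ref{hess}(ii) there remain $O(H^4)$ vectors $\h$. Their integrals over $\maj_Y(L)$ total $O(H^4X^5L_0^2/Y)=O(X^3H^{39/10})$. So it suffices to show that their sum of $\mathbb E_p|\cV_p(\h)|$ is $O(X^{3-\delta}H^4)$. Here $X^3H^4\asymp X^{5.04}$.

The vector $\h=\mathbf 0$ contributes $O(X^5)$. The $O(H^2)$ nonzero vectors in $Z_2$ contribute $O(H^2X^4)=O(X^{5.02})$, since $G_\h$ is not constant for them.

If $\rank M(\h)\ge3$, then $\cV_p(\h)\ll X^{3+\eps}$. To see this, make a linear substitution of bounded height after which the first three leading principal minors of $M(\h)$ are nonzero. Completing squares turns the equation into $U_1^2-bU_2^2=g(z_3,z_4,z_5)$, where $b\ne0$, $g$ has degree two in $z_3$, and all quantities are integers of size $X^{O(1)}$. A triple with $g\ne0$ gives $O(X^\eps)$ solutions. Each of the $O(X^2)$ triples with $g=0$ gives $O(X)$ solutions.

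We may thus discard any set of $O(H^{4-\delta})$ vectors $\h$, and in particular the set in Lemma \ref{hess}(ii). By Pila's theorem \cite{Pi}, an absolutely irreducible hypersurface of degree at least two in $\CC^5$ has $O(H^{7/2+\eps})$ integer points of size $O(H)$. A component not defined over $\Q$ has $O(H^3)$ such points. We are left with the $\h$ which lie on one of the rational hyperplanes $\Pi\subset Z_4$, have $C(\h)\ne0$, and satisfy the conclusion of Lemma \ref{hess}(iii). For these, split the sum over $\z$ into $O(X)$ cosets of $V\cap\Z^5$, and apply Lemma \ref{quad} with $n=4$ and $L=1/2$. This gives
\[\mathbb E_p|\cV_p(\h)|\ll X^{3+\eps}\bigl(H^{-3/4}+P^{-1/2}H^{1/4}\bigr)\ll X^{3-\delta},\]
and \eqref{goal} follows.

\section{The estimates involving quadratic polynomials}\label{squad}
We keep the notation of Lemma \ref{quad}, and put
\[\cN(\gamma)=\#\{(\uu,\vv)\in\Z^{2n}:|\uu|\le X,\ |\gamma M\uu-\vv|\le X^{-1}\}.\]
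If $(\uu,\vv)$ is counted here and $\max(|q|,Y|q\gamma-a|)\le R$, then
\begin{equation}\label{small}
|aM\uu-q\vv|=|q(\gamma M\uu-\vv)-(q\gamma-a)M\uu|\le2R/X.
\end{equation}

\begin{lemma}\label{low}
We have
\[\int_{L<R_Y(\gamma)<X/2}\cN(\gamma)^{1/2}\,d\gamma\ll X^{n/2+\eps}Y^{-1}L^{2-n/2}E^{1/2}.\]
\end{lemma}
\begin{proof}
Let the coprime pair $(q,a)$, with $q\ge1$, attain $R=R_Y(\gamma)<X/2$, and put $\beta=\gamma-a/q$. By \eqref{small}, $aM\uu=q\vv$. Hence $\uu$ lies in the lattice $\{\uu:q\mid M\uu\}$, of index $\prod_iq/(q,d_i)$, and in the body $|\uu|\le X$, $|\beta M\uu|\le X^{-1}$. This body contains the ball of radius $q$, and so it contains $n$ independent lattice vectors. Comparing volume and index, we get
\[\cN(\gamma)\ll X^n\prod_{i=1}^n\frac{(q,d_i)}{q(1+X^2\sigma_i|\beta|)}\le X^n\frac E{R^{n-2}}\Bigl(\frac{(q,d_n)}q\Bigr)^2,\]
where the $i$-th factor was bounded by $\eta_i/R$ for $i\le n-2$. A dyadic range $R_Y(\gamma)\asymp R$ therefore contributes
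\[\ll X^{n/2}E^{1/2}R^{1-n/2}\sum_{q\ll R}(q,d_n)\frac R{qY}\ll X^{n/2+\eps}E^{1/2}R^{2-n/2}Y^{-1}.\qedhere\]
\end{proof}

\begin{lemma}\label{high}
We have
\[\int_{R_Y(\gamma)\ge X/2}\cN(\gamma)\,d\gamma\ll X^\eps\Bigl(E\eta_{n-1}^{1/2}+\frac{E\eta_{n-1}}H+\frac{H^{n-1}}{X^2}\Bigr).\]
\end{lemma}
\begin{proof}
It suffices to treat the range $\frac12XH^\kappa\le R_Y(\gamma)\le XH^\kappa$, where $0\le\kappa\le\frac12$. For each such $\gamma$ there are integers with $aq'-a'q=1$ and
\begin{equation}\label{basis}
|q|,\ Y|q\gamma-a|\le XH^\kappa,\qquad|q'|,\ Y|q'\gamma-a'|\ll XH^{1-\kappa}.
\end{equation}
Adding multiples of $(q,a)$ to $(q',a')$ produces $\gg H^{1-2\kappa}$ such pairs $(q,q')$. Conversely, $(q,q')$ determines $(a,a')$ up to the translation $\gamma\mapsto\gamma+1$. The identity $1=q(q'\gamma-a')-q'(q\gamma-a)$ forces $|q|\gg XH^\kappa$ or $|q'|\gg XH^{1-\kappa}$. So each pair $(q,q')$ arises from a set of $\gamma\in\R/\Z$ of measure $O(1/Y)$.

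The vectors $\bb=aM\uu-q\vv$ and $\cc=a'M\uu-q'\vv$ determine $(\uu,\vv)$, and $q'\bb-q\cc=M\uu$. By \eqref{small}, our integral is therefore $O(H^{2\kappa-1}Y^{-1}\mathcal T)$, where $\mathcal T$ counts integer vectors $\bb,\cc$ and coprime $q,q'$, bounded as in \eqref{basis}, with
\begin{equation}\label{count}
|\bb|\ll H^\kappa,\quad|\cc|\ll H^{1-\kappa},\quad q'\bb-q\cc\in M\Z^n,\quad|M^{-1}(q'\bb-q\cc)|\le X.
\end{equation}

Let $\cU$ be the unit ball and $\mathcal A=\Z^n/M\Z^n$. Let $k$ be the order of $\cc$ in $\mathcal A$, and $k'$ the order of $\bb$ in $\mathcal A/\langle\cc\rangle$. Put $\mathcal K=\cU+[-1,1]H^\kappa M^{-1}\cc$, and let $t,t'\ge1$ be the least powers of two with
\[H^\kappa M^{-1}\cc\in t\,\cU,\qquad H^{1-\kappa}M^{-1}\bb\in t'\mathcal K.\]
There are $O(X^\eps)$ possibilities for $(k,k',t,t')$, and we fix one.

Given $\bb$ and $\cc$, the pair $(q,q')$ lies in a lattice of index $kk'$. The last condition in \eqref{count} implies $q'M^{-1}\bb\in X\mathcal K$, so that $q'\ll XH^{1-\kappa}/t'$. For each real $q'$, the number $q$ is confined to an interval of length $O(XH^\kappa/t)$. Thus $(q,q')$ lies in a symmetric convex region of area $O(Y/tt')$. A line through the origin carries at most two coprime pairs, so the number of coprime pairs is
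\begin{equation}\label{pairs}
\ll1+Y/(kk'tt').
\end{equation}

To count $\bb$ and $\cc$, consider a lattice $M\Z^n\subset\Lambda\subset\Z^n$ and a symmetric convex body $H^{-1}M\cU\subset\mathcal D\subset\cU$. The successive minima $\lambda_i$ of $\Lambda$ with respect to $\mathcal D$ lie in $[1,H]$. For $0\le\rho\le1$ we thus have $1+H^\rho/\lambda_i\le2(H/\lambda_i)^\rho$. By Minkowski's second theorem,
\begin{equation}\label{mink}
\#\bigl(\Lambda\cap O(H^\rho)\mathcal D\bigr)\ll\bigl(H^n\vol\mathcal D/\det\Lambda\bigr)^\rho.
\end{equation}

For $\cc$ take $\rho=1-\kappa$, $\Lambda=\{\x\in\Z^n:k\x\in M\Z^n\}$ and $\mathcal D=\cU\cap tH^{-1}M\cU$. Then $\det\Lambda=|k\mathcal A|\ge d_n/k$ and $\vol\mathcal D\ll t\sigma_n/H$.

For $\bb$, with $\cc$ given, take $\rho=\kappa$, $\Lambda=\{\x\in\Z^n:k'\x\in\Z\cc+M\Z^n\}$ and $\mathcal D=\cU\cap t'H^{-1}M\mathcal K$. Then $\det\Lambda\ge|k'\mathcal A|/k\ge d_{n-1}d_n/(kk'^2)$. Project orthogonally onto the plane spanned by eigenvectors of $M$ belonging to $\sigma_{n-1}$ and $\sigma_n$. The image of $\mathcal K$ has area $O(t)$, and so $\vol\mathcal D\ll tt'^2\sigma_{n-1}\sigma_n/H^2$.

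By \eqref{mink}, and since $\kappa\le\frac12$, the number of pairs $(\bb,\cc)$ is
\[\ll H^n\Bigl(\frac{kt}{\eta_n}\Bigr)^{1-\kappa}\Bigl(\frac{kt(k't')^2}{\eta_{n-1}\eta_n}\Bigr)^\kappa\le kk'tt'E\eta_{n-1}^{1-\kappa}.\]
It is also trivially $O(H^n)$. With \eqref{pairs} this gives $\mathcal T\ll X^\eps(H^n+YE\eta_{n-1}^{1-\kappa})$. The lemma follows, as $H^{2\kappa-1}\eta_{n-1}^{1-\kappa}$ is largest at $\kappa=0$ or $\kappa=\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{quad}]
Fix $\omega_0\in C_c^\infty(\R^n)$ equal to $1$ on the supports of the $\omega_j$. Write $\omega_j(\x)=\omega_0(\x)\int\widehat\omega_j(\xi)e(\xi\cdot\x)\,d\xi$, where $\widehat\omega_j(\xi)\ll(1+|\xi|)^{-n-1}$. It is then enough to treat $\theta_j(\gamma)=e(\gamma m_j)\theta(\gamma)$, uniformly in $\xi$, where
\[\theta(\gamma)=\sum_\z\omega_0(\z/X)e(\gamma G(\z)+\xi\cdot\z/X).\]
Weyl differencing and Poisson summation give
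\[|\theta(\gamma)|^2\ll X^n\sum_{|\uu|\ll X}\sum_{\vv}\bigl(1+X|\gamma M\uu-\vv|\bigr)^{-n-1}\ll X^n\cN(\gamma).\]
In the last step we used that the body defining $\cN(\gamma)$, scaled by $\frac12$ and translated arbitrarily, contains at most $\cN(\gamma)$ integer points. Where $R_Y(\gamma)<X/2$ we take absolute values and apply Lemma \ref{low}. On the rest of $\mi_Y(L)$ we use the inequalities of Cauchy and Bessel in $j$, followed by Lemma \ref{high}.
\end{proof}

\section{The Hessian matrix}
\subsection{The loci of small rank}\label{srank}
In this subsection all variables are essential, so that $\h\mapsto M(\h)$ is injective. The expression $\uu^TM(\h)\vv$ is symmetric in its three arguments, and $\cS=\{\uu:M(\uu)\uu=\mathbf 0\}$ is the singular locus. We need four facts about complex cubic forms. The first goes back to Davenport \cite{Da} (see also \cite[Section 3]{BBGW}), and the last belongs to the theory of Gordan and Noether (see \cite{dB}). We include the proofs.

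\smallskip
(a) \emph{If $\h$ is a general point of an irreducible variety $Z$ and $\uu\in\ker M(\h)$, then $\uu^TM(\vv)\uu=0$ for all $\vv$ tangent to $Z$ at $\h$.} Extend $\uu$ to a local section of the kernel along $Z$, and differentiate $M(\h)\uu(\h)=\mathbf 0$.

(b) \emph{If $\dim Z_1\ge2$, then $\dim\cS\ge3$.} Let $U\subset Z_1$ be an irreducible cone of dimension at least two. For independent $\uu,\uu'\in U$, the images of $M(\uu)$ and $M(\uu')$ are distinct lines. The vector $M(\uu)\uu'=M(\uu')\uu$ lies on both, and so vanishes. Hence the span of $U$ lies in $\cS$. This span is larger than $U$, since a linear space of symmetric matrices of rank at most one has dimension at most one.

(c) \emph{Let $M$ have general rank $r$ on an irreducible variety $Z$. Let $U$ be the closure of the union of the general kernels, and $m=\dim U$. Then $U\subset Z_{r+m-\dim Z}$.} The pairs $(\h,\uu)$ form an irreducible variety of dimension $\dim Z+n-r$, whose fibre over $\uu$ lies in $\ker M(\uu)$.

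(d) \emph{If $M$ has general rank $r<n$ on $\CC^n$, then $r\ge4$, with equality only if $\dim\cS=n-2$.} The forms $x_1^3$ and $x_1^2x_2$ have $r=n$, so our form is squarefree and $\dim\cS\le n-2$. Apply (c) with $Z=\CC^n$. Then $U\subset\cS$ by (a), and $m>n-r$ because the kernel is not constant. If $r+m-n\ge2$, the claim follows from $m\le n-2$. Otherwise $U\subset Z_1$. In that case $n-r=1$, while $n-2\ge\dim\cS\ge3$ by (b), and the claim follows again.

\begin{proof}[Proof of Lemma \ref{geom}]
We may assume that all $n\ge5$ variables are essential. A general plane section of $C=0$ is an irreducible cubic curve, with at most one singular point. So if $\dim\cS=n-2$, the top-dimensional part of $\cS$ is a single linear space $\ell_1=\ell_2=0$. It is then rational, and $C$ is of type (II). Hence $\dim\cS\le n-3$, and by (d) the general rank of $M$ is at least five.

\emph{Step 1: an irreducible hypersurface $Z\subset Z_3$ is a hyperplane.} Suppose not. For general $\h\in Z$ and $\uu\in\ker M(\h)$, the vector $M(\uu)\uu$ is normal to $Z$ by (a). So $\cS\cap\ker M(\h)$ has dimension at least $n-4$. We obtain an irreducible variety of pairs $(\h,\uu)$ with $\mathbf 0\ne\uu\in\cS$ and $M(\uu)\h=\mathbf 0$, which dominates $Z$ and has dimension at least $2n-5$. Let $U\subset\cS$ be the closure of its second projection. The fibres lie in $Z\cap\ker M(\uu)$, and so have dimension at most $n-2$. It follows that $\dim U=n-3$ and $U\subset Z_2$.

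For $\uu\in U$ the quadratic form $M(\uu)$ factors as $\ell_\uu\ell'_\uu$. It vanishes on $\cS$, so we may assume that $\ell_\uu$ vanishes on $U$. For $\uu,\uu_0\in U$ the vector $M(\uu)\uu_0$ is then a multiple of both $\ell_\uu$ and $\ell_{\uu_0}$. If it is not always zero, then $\ell_\uu$ is proportional to a fixed form for general $\uu$, and this form vanishes on $Z$. If it is always zero, the span of $U$ lies in $\cS$, so $U$ is linear. Then (a), applied to $U$, shows that $\ell_{\uu_0}\ell'_{\uu_0}$ vanishes on $Z$. Either way $Z$ is a hyperplane.

\emph{Step 2: $Z_3$ contains no hyperplane.} Suppose that it contains $x_1=0$, in complex coordinates. Write $C=C_0+x_1Q_0+x_1^2\ell$ with $C_0,Q_0$ independent of $x_1$. By (d), the form $C_0\ne0$ has $s\le3$ essential variables, say $x_2,\dots,x_{s+1}$, and its Hessian matrix $M_0$ in these variables has nonzero determinant.

If $Q_0$ involves no further variable, then $n=5$, $s=3$ and $\ell$ involves $x_5$. On $h_1=0$ the leading $4\times4$ minor of $M(\h)$ then has a nonzero term in $h_5$, which is impossible. So $Q_0$ involves some $x_j$ with $j>s+1$. On $h_1=0$ the principal minor with indices $1,\dots,s+1,j$ equals $-(\partial_jQ_0)^2\det M_0\ne0$. Thus $s=1$, and $C$ restricts to a cube $x_2^3$ on $x_1=0$.

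Suppose that $C$ also restricts to a cube $\ell_2^3$ on a different hyperplane $\ell_1=0$. Comparing on the intersection shows that $\ell_2$ lies in the span of $x_1,x_2,\ell_1$. Then $C=C_1(x_1,x_2,\ell_1)+x_1\ell_1\ell_3$ has at most four essential variables. So the hyperplane is unique, hence rational, and $C$ is of type (I). This contradiction shows that $\dim Z_3\le n-2$.

\emph{Step 3: restriction to five variables.} Take a general two-dimensional subspace $W_0$. For $\mathbf 0\ne\h\in W_0$, the form $M(\h)$ has rank at least four and is nonzero on $W_0$. Outside finitely many directions $\h$, it has rank at least five and is nondegenerate on $W_0$. Let $W$ be spanned by $W_0$ and three further vectors.

For each of the finitely many directions, a general triple makes $\rank M(\h)|_W\ge4$. For the other directions, $\rank M(\h)|_W-2$ is the rank of the Gram matrix of the triple under a form of rank at least three. This rank is three in general. The three principal $2\times2$ minors have no common factor, so the rank is at most one only in codimension at least two. As the directions form a curve, a general triple makes $\rank M(\h)|_W\ge4$ for all nonzero $\h\in W_0$.

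Thus $C|_W$ has $\dim Z_4\le4$ and $\dim Z_3\le3$. These conditions on $W$ are Zariski open. By Bertini's theorems we can therefore choose a rational $W$ for which, in addition, $C|_W$ is absolutely irreducible and has $\dim\cS\le2$.

\emph{Step 4: the remaining ranks for $C|_W$.} We have $Z_0=\{\mathbf 0\}$ since $\det M\ne0$, and $\dim Z_1\le1$ by (b). Suppose that $Z_2$ has a component $Z$ of dimension three. Then (c) gives $U\subset Z_{m-1}$, which excludes $m=4$ and $m=5$. So the kernel is a constant three-dimensional space $U$, and $M$ maps the span of $Z$ onto the three-dimensional space of quadratic forms on $W/U$. This gives $\dim Z_1\ge2$, a contradiction.
\end{proof}

\subsection{The elementary divisors and singular values}\label{sdiv}
\begin{lemma}\label{poly}
Let $f\in\Z[t]$ have degree $d\ge1$ and leading coefficient $a\ll1$. For an integer $g\ge1$ and $B\ge1$, there are $O_d(g^\eps B^{1/d})$ integers $t$ with $g\mid f(t)$ and $|f(t)|\le gB$.
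\end{lemma}
\begin{proof}
At infinity and at each prime dividing $g$, record a root of $f$ nearest to $t$. There are $O(g^\eps)$ possible records. Two solutions with the same record satisfy $t-t'\ll(gB)^{1/d}$ and $g\mid a(t-t')^d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hess}]
We begin with two remarks. First, suppose that boundedly many integer polynomials of bounded degree, with coefficients of size $H^{O(1)}$, have no common complex zero. By the effective Nullstellensatz and Cramer's rule, their ideal contains a nonzero integer of size $H^{O(1)}$. So only $O(H^\eps)$ integers occur as common divisors of their values. In particular, on an affine subspace $\h+V$ which misses $Z_r$, with $V$ fixed and rational, the numbers $d_1,\dots,d_{r+1}$ take $O(H^\eps)$ values.

Secondly, for $r\in\{1,3\}$ consider the rational subspaces $V$ of dimension $4-r$ with $V\cap Z_{r+1}=\{\mathbf 0\}$. Each set $Z_r+V$ is closed, since projection along $V$ is finite on the cone $Z_r$. If $\h\notin Z_r$, then $\h\notin Z_r+V$ for general $V$, by \eqref{good}. By the Noetherian property there is a fixed finite family of such $V$ with $\bigcap_V(Z_r+V)=Z_r$.

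(i) Take $r=3$. The relevant $\h$ are covered by $O(H^4)$ lines $\h_0+t\vv$ which miss $Z_3$. On each, $f(t)=\det M(\h_0+t\vv)$ is a quintic with bounded leading coefficient. Its divisor $g=d_1d_2d_3d_4^2$ takes $O(H^\eps)$ values, and $D(\h)\le H^5g/|f(t)|$. Splitting $|f(t)|/g$ dyadically and applying Lemma \ref{poly}, we see that each line contributes $O(H^{1+\eps})$.

(ii) Take $r=1$. There are $O(H^2)$ cosets $\h_0+V$ to consider, and on each of them $d_2$ takes $O(H^\eps)$ values. Let $\h,\h'$ lie in one coset, both with $d_2=g$ and $\sigma_2<gH^{3/5}$, and put $\vv=\h-\h'$. Then $\sigma_3(M(\vv))\le2gH^{3/5}$. Moreover $M(\vv)$ is congruent modulo $g$ to an integer matrix of rank at most two, so $g\mid d_3(M(\vv))$.

Since $V\cap Z_2=\{\mathbf 0\}$, compactness gives $\sigma_3(M(\vv))\gg|\vv|$, and the Nullstellensatz gives $d_3(M(\vv))\mid c\gcd(\vv)$ for a fixed integer $c\ge1$. Hence $|\vv|\ll gH^{3/5}$, and $g/(g,c)$ divides $\vv$. This leaves $O(H^{9/5})$ possibilities for $\vv$.

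(iii) If $M(\h)$ has rank four, its restriction to a hyperplane $V$ has rank at most two only if $V$ contains the kernel and satisfies one further condition. If $M(\h)$ has rank three, so has its restriction to a general $V$. By \eqref{good} and a dimension count, we can thus choose a rational $V$ such that $\det M'$ is not identically zero on $\Pi$, and $Z'=\{\h\in\Pi:\rank M'(\h)\le2\}$ has dimension at most two.

Fix a primitive $\vv\in\Pi\cap\Z^5$ and a $3\times3$ minor $f$ of $M'$ with $f(\vv)\ne0$. Discard the $O(H^3)$ points with $\det M'(\h)=0$ or $\h\in Z'+\CC\vv$. The others lie on $O(H^3)$ lines with direction $\vv$, on each of which $g=d_1d_2d_3$ takes $O(H^\eps)$ values. If $\eta_1\eta_2\eta_3>H^{1/2}$, then $g\mid f(\h)$ and $|f(\h)|\le\sigma_1\sigma_2\sigma_3<gH^{5/2}$. By Lemma \ref{poly} this happens $O(H^{5/6+\eps})$ times on each line.
\end{proof}

\section{The exceptional forms}\label{sexc}
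It remains to prove Proposition \ref{special}. By Minkowski's inequality we may assume that all variables are essential. Let $\|w\|_N\le1$ and $\mi=\mi(X^{1/4})$.

\subsection{Forms of type (I)}
After a unimodular substitution, $C=x_1Q(\x)+ax_2^3$ with $Q$ integral and $0\ne a\in\Z$. Then
\[S(\alpha)=\sum_{x_1\ne0}\sum_{x_2}e(\alpha ax_2^3)\theta_{x_1,x_2}(\alpha x_1),\qquad\theta_{x_1,x_2}(\gamma)=\sum_{x_3,\dots,x_n}w(\x/X)e(\gamma Q(\x)).\]
Put $L=X^{1/24}$ and write $S=S_1+S_2$, where $S_1$ contains the terms with $\alpha x_1\in\mi_{X^2}(L)$.

Let $B$ be the Hessian matrix of $Q$. If $u_1=u_2=0$, then $\partial_\uu C=x_1\x^TB\uu$. Hence $B$ is injective on such $\uu$, and some $n-2\ge3$ coordinates of $B\uu$ determine $\uu$. Weyl differencing and \eqref{lin} give
\[\sum_{x_1,x_2}|\theta_{x_1,x_2}(\gamma)|^2\ll X^n\sum_{\substack{|\uu|\ll X\\u_1=u_2=0}}\prod_i\bigl(1+X\|\gamma(B\uu)_i\|\bigr)^{-2}\ll X^{2n-2}R_{X^2}(\gamma)^{-3}.\]
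The integral of this over $\mi_{X^2}(L)$ is $O(X^{2n-4}/L)$.

For fixed $x_1$, the term of $S_1$ indexed by $x_2$ has its Fourier coefficients supported on $ax_2^3+x_1\Z$. It is therefore orthogonal to all but $O(X^{1+\eps}/\rad(x_1))$ of the other terms. By Rankin's trick, $\sum_{0<|x_1|\ll X}1/\rad(x_1)\ll X^\eps$. The inequalities of Minkowski and Cauchy in $x_1$ now give $\int_0^1|S_1|^2\ll X^{2n-3+\eps}/L$.

If $x_1$ occurs in $S_2(\alpha)$, it divides an integer $0\ne v\ll LX$ with $\|\alpha v\|\le LX^{-2}$. Thus $R=R_{X^3}(\alpha)\ll LX$, and by \eqref{lin} there are $O(LX^{1+\eps}/R)$ such $x_1$. For $\alpha\in\mi$, Weyl's inequality bounds the cubic sum over $x_2$, with all other variables fixed, by $O(X^{15/16+\eps})$. So $S_2(\alpha)\ll LX^{n-1/16+\eps}/R$. Summing over dyadic ranges of $R$, we get $\int_\mi|S_2|^2\ll L^2X^{2n-3-1/8+\eps}$. Both contributions are $O(X^{2n-3-1/24+\eps})$.

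\subsection{Forms of type (II)}
Here $n=5$. After a unimodular substitution, $C=\sum_{i=1}^3y_iq_i(\x)+c(\x)$, where $\x=(x_1,x_2)$ and the $q_i$ are linearly independent quadratic forms. Write $S=\sum_\x\theta_\x$, where $\theta_\x$ is the sum over $\y$.

Let $\x=g\x_0$ with $g\ge1$, $\x_0$ primitive and $|\x_0|=B$. The integer solutions of $\sum y_iq_i(\x_0)=0$ form a lattice of determinant $\asymp B^2$. It contains two independent vectors of length $O(B)$, which come from the two linear syzygies of $x_1^2,x_1x_2,x_2^2$. So it has $O(X^2/B^2)$ points in any ball of radius $O(X)$.

Fix $\x_0$. A nonzero value of $C$ arises from $O(X^\eps)$ values of $g$, since $g$ divides it. Treating the value zero separately, we get
\[\int_0^1\Bigl|\sum_g\theta_{g\x_0}\Bigr|^2\ll X^\eps\cdot\frac{X^4}B\cdot\frac{X^2}{B^2}+\Bigl(\frac{X^3}{B^3}\Bigr)^2\ll\frac{X^{6+\eps}}{B^3}.\]
Let $S_1$ consist of the terms with $\x=\mathbf 0$ or $B\le X^{7/8}$, and put $S_2=S-S_1$. Minkowski's inequality gives $\int_0^1|S_1|^2\ll X^{7-1/8+\eps}$.

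For $S_2$ we use
\[|\theta_\x(\alpha)|\ll X^3\prod_i\bigl(1+X\|\alpha q_i(\x)\|\bigr)^{-2}\ll\sum_{\y\in\Z^3}\prod_i\exp(-|y_i|/X)\,e(\alpha y_iq_i(\x)).\]
The second bound gives $\int_0^1|\theta_\x|\ll X^2/B^2$, and hence $\int_0^1|S_2|\ll X^{17/8}$. Some integer combination of the $q_i$ is a nonzero multiple of $x_1^2+x_2^2$, and this takes each value $O(X^\eps)$ times. So the first bound and \eqref{lin} give, for $\alpha\in\mi$,
\[S_2(\alpha)\ll X^{3+\eps}\sum_{v\ll X^2}(1+X\|\alpha v\|)^{-2}\ll X^{19/4+\eps}.\]
Thus $\int_\mi|S_2|^2\ll X^{7-1/8+\eps}$. Proposition \ref{special} follows, and with it both theorems.

\section{Final remarks}
Our results do not cover forms with three or four essential variables, nor inhomogeneous polynomials with an exceptional cubic part. In four variables the term $\h=\mathbf 0$ forces $P<X^{1/3}$, and Lemma \ref{quad} is then too weak. For nonsingular quaternary forms, Hooley \cite{Ho} obtained the analogue of Theorem \ref{second}(iii) under a Riemann hypothesis for Hasse--Weil $L$-functions.

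In degree four, a theorem for all irreducible polynomials depending on sufficiently many variables would include $(x_1^2+\dots+x_n^2)^2+1$. It would therefore produce infinitely many primes of the form $m^2+1$.

\end{document}
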